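\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Minimal periodic orbits on closed manifolds]{Hyperbolicity of minimal periodic orbits on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Tonelli Lagrangians with any number of degrees of freedom, a $C^3$-generic potential makes all minimal periodic orbits hyperbolic. For $C^k$-generic potentials with $k\ge4$, this holds for every Lagrangian if and only if the configuration manifold is an orientable surface or its first Betti number is zero.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n\ge2$. Let $L:TM\to\mathbb{R}$ be an autonomous Tonelli Lagrangian of class $C^3$: it is superlinear in the velocity and its Hessian in the velocity is positive definite. We perturb $L$ by potentials $P\in C^k(M)$, where $k\ge 2$ is an integer or $\infty$.

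For $c\in H^1(M,\mathbb{R})$, represented by a closed 1-form $\eta_c$, put
$$
\alpha_P(c)=-\min_{\mu}\int(L+P-\eta_c)\,d\mu,
$$
where $\mu$ ranges over the probability measures invariant under the flow of $L+P$. A measure attaining the minimum is called $c$-minimal \cite{Mat}. A periodic orbit is {\it minimal} if it lies in the support of a $c$-minimal measure for some $c$. Fixed points count as periodic orbits, with least period zero.

The {\it multipliers} of a non-stationary periodic orbit are the eigenvalues of its linearized first return map in the energy level. The orbit is {\it non-degenerate} if $1$ is not a multiplier, and {\it hyperbolic} if no multiplier has modulus one. A fixed point is hyperbolic if the linearized vector field has no eigenvalue on the imaginary axis.

Cheng and Zhou \cite{CZ1} proved that for $M=\mathbb{T}^2$ and $L\in C^r$, $r\ge4$, all minimal periodic orbits of $L+P$ are hyperbolic when $P$ is $C^r$-generic. We determine all the manifolds and all the $C^k$-topologies for which this statement is true.

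\begin{theo}\label{main}
Let $2\le k\le\infty$, and assume one of the following:
\begin{enumerate}
\item[(i)] $k\le3$;
\item[(ii)] $M$ is an orientable surface;
\item[(iii)] $H^1(M,\mathbb{R})=0$.
\end{enumerate}
Then there is a residual set $\mathfrak{P}\subset C^k(M)$ such that, for $P\in\mathfrak{P}$, every minimal periodic orbit of $L+P$ is hyperbolic. For each $N$, hyperbolicity of all minimal periodic orbits with least period and energy at most $N$ is an open and dense property in $C^k(M)$.
\end{theo}

In all other cases, for instance on $\mathbb{T}^3$ or on the Klein bottle with $k\ge4$, the conclusion fails.

\begin{theo}\label{counter}
If $M$ satisfies neither {\rm(ii)} nor {\rm(iii)}, there are a smooth Lagrangian $L_0$, the sum of a Riemannian kinetic energy and a potential, and $\varepsilon>0$ with the following property. Whenever $\|P\|_{C^4}<\varepsilon$, the Lagrangian $L_0+P$ has a minimal periodic orbit with multiplier $-1$.
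\end{theo}

Even then, the non-hyperbolic orbits are exceptional.

\begin{theo}\label{general}
Let $M$ be arbitrary and $3\le k\le\infty$. For $P$ in a residual subset of $C^k(M)$, at most countably many minimal periodic orbits of $L+P$ are not hyperbolic. Each such orbit is non-stationary, non-degenerate and non-zero in $H_1(M,\mathbb{R})$, and it is one-sided if $n=2$. Its local continuation in the energy is hyperbolic on one side and is not minimal on the other.
\end{theo}

\noindent{\bf Remark}. These statements concern all cohomology classes at once, so the orbits come in families parametrized by the energy. Besides \cite{CZ1}, such families were studied for mechanical systems on $\mathbb{T}^2$ by Kaloshin and Zhang \cite[Appendix A]{KZ} and by Marco \cite{Mar}. In any dimension, generic hyperbolicity of a minimal periodic orbit for one fixed class is due to Contreras and Iturriaga \cite{CI}. Case (iii) is essentially their result and is included to complete the classification. Bernard \cite{Be} proved generic non-degeneracy of all periodic orbits on one fixed energy level. On surfaces, Massart \cite{Mas} treats an open dense set of classes, and \cite{CFR,Co} describe the Aubry set of one fixed class for $C^2$-generic potentials. Arnaud \cite{Ar} showed that orbits minimizing the action for one fixed period need not be hyperbolic in higher dimension. That notion of minimality is weaker than the one used here.

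\medskip

The threshold between $C^3$ and $C^4$ has the following origin. Along a family of minimal orbits, multipliers can reach the unit circle away from $1$, as in the period doubling bifurcation \cite{Me}. Whether the orbit is still minimal at that moment is decided by the fourth order terms of the action. A $C^3$-small potential can overcome these terms, while a $C^4$-small one in general cannot.

\section{Variational Set-up}

Let $H$ be the Hamiltonian of $L$, so that $H-P$ is the Hamiltonian of $L+P$. We use three standard facts.
\begin{enumerate}
\item[(M1)] The function $\alpha_P$ is convex and superlinear. The union of the supports of the $c$-minimal measures is a Lipschitz graph over its projection to $M$ \cite{Mat}.
\item[(M2)] This set lies in the energy level $\alpha_P(c)$ \cite{Ca}, and every invariant probability measure supported in it is $c$-minimal \cite{Man,CDI}.
\item[(M3)] The number $\alpha_P(c)$ is the least $E$ such that $\int_\zeta(L+P-\eta_c+E)\,dt\ge0$ for every absolutely continuous closed curve $\zeta$ \cite{Man,CDI}.
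\end{enumerate}
By (M2) and (M3), a periodic orbit $\gamma$ of energy $E$ is minimal if and only if there is a class $c$ such that
\begin{equation}\label{min}
\int_\zeta(L+P+E)\,dt\ge\langle c,[\zeta]\rangle\quad\text{for all closed curves }\zeta,
\end{equation}
with equality for $\zeta=\gamma$. In that case $E=\alpha_P(c)$. By (M1), a non-stationary minimal periodic orbit solves a Lipschitz first order equation on its image in $M$. It is therefore an embedded curve whose velocity never vanishes.

\begin{lem}\label{compact}
Let $P_j\to P$ in $C^2$, and let $\gamma_j$ be a minimal periodic orbit of $L+P_j$ with least period and energy at most $N$. Along a subsequence, $\gamma_j$ converges to a minimal periodic orbit $\gamma$ of $L+P$ with the same bounds. If $\gamma$ is hyperbolic, so are all but finitely many terms of the subsequence.
\end{lem}

\begin{proof}
By (M3) we have $|\alpha_{P_j}-\alpha_P|\le\|P_j-P\|_{C^0}$. Superlinearity then shows that the classes $c_j$ in (\ref{min}) are bounded. We may assume that the classes, the energies, the periods and the initial conditions converge. The inequality (\ref{min}) passes to the limit. So does the equality, written as a time average. Hence $\gamma$ is minimal.

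Suppose that $\gamma$ is a hyperbolic fixed point. For a $C^1$-close vector field, the only orbit that stays near it is a hyperbolic fixed point, so $\gamma_j$ is this point. Suppose that $\gamma$ is hyperbolic and non-stationary. The least periods of $\gamma_j$ tend to a positive multiple of that of $\gamma$. The multipliers of $\gamma_j$ then tend to a fixed positive power of those of $\gamma$, and so they lie off the unit circle.
\end{proof}

Let $\mathfrak{O}_N$ be the set of potentials for which all minimal periodic orbits with least period and energy at most $N$ are hyperbolic. Let $\mathfrak{O}_*$ be the set of those for which all minimal fixed points are hyperbolic. By Lemma \ref{compact}, these sets are open in $C^2(M)$.

From now on we fix $k\ge3$, until the case $k=2$ is deduced at the end of Section 4. As in \cite{CZ1}, we restrict the system to an energy level and use the angle along the orbit as time.

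Let $\gamma_0$ be a non-stationary minimal periodic orbit of $L+P_0$, with energy $E_0$, and put $m=n-1$. A tubular neighborhood of a smooth approximation of $\gamma_0$ carries coordinates
$$
(\tau,x)\in\mathbb{R}\times\mathbb{R}^m,\qquad(\tau,x)\sim(\tau+1,Ox),\qquad O=\operatorname{diag}(\pm1,1,\dots,1),
$$
in which $\gamma_0$ is a $C^3$ graph $x=\sigma_0(\tau)$ with $\dot\tau>0$. Define
$$
\bar L(\tau,x,w,e)=\min_{s>0}\ s\big[L(\tau,x,1/s,w/s)+e\big].
$$
The function under the minimum has positive definite Hessian in $(s,w)$. Its $s$-derivative vanishes exactly when the velocity $(1,w)/s$ has energy $e$ for $L$. Hence, near the values taken along $\gamma_0$ with $e=E_0+P_0$, the minimizer $s$ is a $C^2$ function, $\partial_e\bar L=s$ and $\partial_w^2\bar L>0$. The first derivatives of $\bar L$ are $C^2$, so $\bar L$ is $C^3$. If a graph $x(\tau)$ is parametrized by $dt=s\,d\tau$, then
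\begin{equation}\label{red}
\int(L+P+E)\,dt=\int\bar L\Big(\tau,x,\frac{dx}{d\tau},E+P(\tau,x)\Big)d\tau.
\end{equation}
By the Maupertuis principle \cite[\S45]{Arn}, the extremals of the right-hand side are the orbits of $L+P$ with energy $E$. We write $y=\partial_w\bar L$ for the momentum.

By (\ref{min}), the double iterate of a minimal orbit minimizes (\ref{red}) among $C^1$-close closed graphs. Jacobi's necessary condition shows that the orbit has no point conjugate to $\tau=0$ in $(0,1]$. Consequently, for $x_0,x_1$ near $\sigma_0(0)$ and $(E,P)$ near $(E_0,P_0)$, there is a unique extremal $X(\tau;x_0,x_1,E)$ near $\sigma_0$ with $X(0)=x_0$ and $X(1)=Ox_1$. Denote its action by $S_P(x_0,x_1,E)$, and put
$$
F_P(x,E)=S_P(x,x,E).
$$
Let $y_0,y_1$ be the momenta at the two ends, read in the section $\{\tau=0\}$. The first variation formula gives
\begin{equation}\label{first}
\begin{gathered}
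\partial_{x_0}S_P=-y_0,\qquad\partial_{x_1}S_P=y_1,\qquad\partial_ES_P=\int_0^1s\,d\tau,\\
\frac{d}{da}\Big|_{a=0}S_{P+aV}=\mathscr{K}V:=\int_0^1V(\tau,X(\tau))\,s\,d\tau.
\end{gathered}
\end{equation}
Thus $S_P$ generates the return map, and $\partial_{x_0}\partial_{x_1}S_P$ is invertible. The reduced flow is $C^2$, so all the right-hand sides in (\ref{first}) are $C^2$. It follows that, for smooth $V_j$, the function $S_{P+\sum a_jV_j}$ is $C^3$ in $(x_0,x_1,E,a)$. Its derivatives up to order three depend continuously on $P$ in the $C^3$-topology.

A {\it chart} centered at $(P_0,\gamma_0)$ consists of an open neighborhood $\mathfrak{U}\subset C^k(M)$ of $P_0$, a closed ball $D$ around $\sigma_0(0)$ and a closed interval $I$ around $E_0$ on which this construction is valid. Conditions imposed on a chart are always required on a slightly larger open ball and interval. The {\it orbits of the chart} are the periodic orbits given by the critical points $x\in D$ of $F_P(\cdot,E)$, with $P\in\mathfrak{U}$ and $E\in I$.

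\begin{lem}\label{cover}
Suppose that a chart is assigned to each pair $(P_0,\gamma_0)$ of some collection and is centered at that pair. Then countably many of these charts contain all the pairs of the collection.
\end{lem}

\begin{proof}
Represent a pair by the potential, an initial condition and the least period. These triples form a subset of the separable metrizable space $C^k(M)\times TM\times\mathbb{R}$. If a triple is close to the triple of the center of a chart, its orbit winds once around the tube, close to $\sigma_0$, and so is an orbit of that chart. The lemma follows from the Lindel\"of property.
\end{proof}

For an orbit of a chart, let $S_{ij}=\partial_{x_i}\partial_{x_j}S_P(x,x,E)$, so that $S_{10}=S_{01}^t$. Consider the Hermitian matrices
$$
\mathbf{J}(\omega)=S_{00}+S_{11}+\omega S_{01}+\bar\omega S_{10},\qquad|\omega|=1.
$$
Note that $\mathbf{J}(1)=\partial_x^2F_P$. The next lemma is classical in substance (see \cite{Bo,MM,KM}).

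\begin{lem}\label{criterion}
Let $\gamma$ be an orbit of a chart, given by the critical point $x$.
\begin{enumerate}
\item A number $\omega$ of modulus one is a multiplier if and only if $\mathbf{J}(\omega)$ is singular.
\item If $\gamma$ is minimal, then $x$ is a minimum point of $F_P(\cdot,E)$ and $\mathbf{J}(\omega)\ge0$ for all $\omega$.
\item If $n=2$ and $\gamma$ is minimal, two-sided and non-degenerate, then it is hyperbolic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (\ref{first}), the orbits of the linearized return map correspond bijectively, through their $x$-components, to the solutions of
\begin{equation}\label{jacobi}
S_{10}\xi_{i-1}+(S_{00}+S_{11})\xi_i+S_{01}\xi_{i+1}=0.
\end{equation}
The sequence $\xi_i=\omega^iv$ is a solution exactly when $\mathbf{J}(\omega)v=0$.

(2) An $l$-periodic sequence $(x_i)$ defines a closed broken extremal homologous to $l\gamma$. By (\ref{min}),
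$$
\sum_{i\in\mathbb{Z}/l}\big[S_P(x_i,x_{i+1},E)-S_P(x,x,E)\big]\ge0.
$$
The case $l=1$ is the first assertion. If $\omega^l=1$, the Hermitian extension of the Hessian of this sum takes the value $l\langle\mathbf{J}(\omega)v,v\rangle$ on $(\omega^iv)_i$. Hence $\mathbf{J}(\omega)\ge0$ at the roots of unity, and by continuity everywhere.

(3) Here $m=1$ and $O=1$. The Jacobi field with initial value $0$ and initial momentum $1$ is positive on $(0,1]$, because there is no conjugate point. By (\ref{first}), its value at $\tau=1$ is $-1/S_{01}$. Thus $S_{01}<0$, and
$$
\mathbf{J}(\omega)=\mathbf{J}(1)-2S_{01}(1-\operatorname{Re}\omega)\ge\mathbf{J}(1)>0.\qedhere
$$
\end{proof}

\section{Non-degeneracy of minimal orbits}

We first exclude the multiplier $1$. A degenerate minimum is a phenomenon of codimension two, and only the one parameter $E$ is available. For families of functions this principle is the subject of \cite{CZ1,CZ2}. The argument below needs only three derivatives, because it applies Sard's theorem between manifolds of equal dimension.

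\begin{theo}\label{nondeg}
For $P$ in a residual subset of $C^k(M)$, every non-stationary minimal periodic orbit of $L+P$ is non-degenerate.
\end{theo}

\begin{proof}
By Lemma \ref{cover}, it suffices to find a chart centered at a given $(P_0,\gamma_0)$ such that the potentials having a degenerate minimal orbit in the chart form a nowhere dense set.

At $(P_0,E_0)$, the map $(\tau,x)\mapsto(\tau,X(\tau;x,x,E_0))$ is a $C^2$ local diffeomorphism near $(0,\sigma_0(0))$, since $X(0;x,x,E_0)=x$. In the coordinates that it defines, take
$$
V=\chi(\tau)\psi(x)/s(\tau,x).
$$
Here $\chi$ is smooth, has integral one and is supported in a short interval $(0,\tau_1)$, and $\psi$ is smooth with small support. Then $V\in C^2(M)$ and $\mathscr{K}V(x,x,E_0)=\psi(x)$. So the continuous linear map that sends $V\in C^2(M)$ to the 2-jet of $x\mapsto\mathscr{K}V(x,x,E_0)$ at $\sigma_0(0)$ is onto. Its target has finite dimension, so there are smooth functions $V_1,\dots,V_d$ whose images span it.

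For $v$ in the unit sphere $\mathbb{S}^{m-1}$, put
$$
G_P(x,E,v)=\big(\partial_xF_P(x,E),\ \partial_x^2F_P(x,E)v\big)\in\mathbb{R}^{2m}.
$$
This is a $C^1$ map on a manifold of dimension $2m$. By the choice of the $V_j$, the derivative of $G_{P+\sum a_jV_j}$ with respect to $a$ is onto at the center, for every $v$. We shrink the chart so that it is onto throughout.

Fix $P\in\mathfrak{U}$. The zeros of $G_{P+\sum a_jV_j}$ in the variables $(x,E,v,a)$, with $a$ small, form a $C^1$ manifold of dimension $d$. Sard's theorem applies to its $C^1$ projection to $a\in\mathbb{R}^d$. Hence $0$ is a regular value of $G_{P+\sum a_jV_j}$ for almost every small $a$. The set of $P\in\mathfrak{U}$ for which $G_P$ has a critical zero in the compact set $D\times I\times\mathbb{S}^{m-1}$ therefore has empty interior. It is also closed in $\mathfrak{U}$, so it is nowhere dense.

It remains to see that a degenerate minimal orbit gives a critical zero. At the corresponding point $(x,E)$, let $A=\partial_x^2F_P$ and $C=\partial_x^3F_P$, and choose a unit vector $v\in\ker A$. Since $x$ is a minimum point, the cubic form $C$ vanishes on $\ker A$. By polarization, $C(v,v,\cdot)$ is orthogonal to $\ker A$. Thus $C(v,v,\cdot)=-Aw$ for some $w\perp\ker A$, and in particular $w\perp v$. Then $G_P(x,E,v)=0$ and
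$$
dG_P(v,0,w)=\big(Av,\ C(v,v,\cdot)+Aw\big)=0.
$$
So this zero is critical.
\end{proof}

We turn to the other multipliers of modulus one. Suppose that the center of the chart is non-degenerate. After shrinking the chart, $F_P(\cdot,E)$ has positive definite Hessian on $D$ and has exactly one critical point $x_P(E)$ there. For $\nu=(\omega,v)$, with $|\omega|=1$ and $v$ a unit vector of $\mathbb{C}^m$, define at this critical point
$$
Q_P(E,\nu)=\langle\mathbf{J}(\omega)v,v\rangle,\qquad\lambda_P(E)=\min_\nu Q_P(E,\nu).
$$
The function $Q_{P+aV}$ is $C^1$ in $(E,a)$, and it and these derivatives are continuous in $(P,E,\nu)$. By Lemma \ref{criterion}, the orbit is hyperbolic if $\lambda_P(E)>0$, it is not hyperbolic if $\lambda_P(E)=0$, and it is not minimal if $\lambda_P(E)<0$.

We call a zero $E_1$ of $\lambda_P$ {\it simple} if $\partial_EQ_P(E_1,\cdot)$ is everywhere positive, or everywhere negative, on the compact set $\{\nu:Q_P(E_1,\nu)=0\}$. In that case, for $(P',E)$ near $(P,E_1)$, the minimum defining $\lambda_{P'}(E)$ is attained in a fixed compact neighborhood of this set, on which $\partial_EQ_{P'}$ has the same sign. Hence:
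\begin{equation}\label{mono}
\begin{gathered}
\text{there is an interval around $E_1$ on which $\lambda_{P'}$ is strictly monotone}\\
\text{for all $P'$ near $P$.}
\end{gathered}
\end{equation}

\begin{theo}\label{simple}
Every non-degenerate minimal periodic orbit is the center of a chart in which, for $P$ in an open dense subset $\mathfrak{U}'\subset\mathfrak{U}$,
\begin{enumerate}
\item all zeros of $\lambda_P$ in $I$ are simple, and hence finite in number;
\item $F_P(x_P(E),E)\ne0$ at each of these zeros.
\end{enumerate}
\end{theo}

\begin{proof}
Let $V_0$ equal $|x-\sigma_0(\tau)|^2$ near $\gamma_0$. At the center, $\mathscr{K}V_0$ vanishes together with its first derivatives in $(x_0,x_1)$. Its Hessian is $2\int_0^1|\delta X|^2s\,d\tau$, where $\delta X$ is the Jacobi field with the given end values, and so it is positive definite. Consequently, at the center, the $a$-derivative of $x_{P_0+aV_0}$ vanishes. The $a$-derivative of $Q_{P_0+aV_0}$ is the value of this Hessian, extended as a Hermitian form, on $(v,\omega v)$. It is positive.

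Write $f_P(E)=F_P(x_P(E),E)$. Then $\partial_Ef$ is the period, which is positive, and $\partial_af=\mathscr{K}V_0=0$ at the center. All these $a$-derivatives depend continuously on the direction of perturbation in the $C^2$-topology. We may therefore replace $V_0$ by a smooth function $V$ and shrink the chart so that, for some $\kappa>0$ and all $\nu$,
\begin{equation}\label{push}
\partial_aQ\ge\kappa,\qquad\partial_aQ-\frac{\partial_af}{\partial_Ef}\,\partial_EQ\ge\kappa
\end{equation}
throughout the chart, along the lines $a\mapsto P+aV$.

Property (1) fails exactly when there are $E\in I$, $\nu_1$ and $\nu_2$ with
$$
\lambda_P(E)=Q_P(E,\nu_1)=Q_P(E,\nu_2)=0,\qquad\partial_EQ_P(E,\nu_1)\ge0\ge\partial_EQ_P(E,\nu_2).
$$
By compactness this is a closed condition on $P$. So is the failure of (2). It remains to prove that each of the two properties is dense.

Fix $P\in\mathfrak{U}$ and a small $\delta>0$. On $I\times[-\delta,\delta]$, the function $\lambda_{P+aV}(E)$ is Lipschitz and increases in $a$ at rate at least $\kappa$. Its zero set is therefore the graph $a=g(E)$ of a Lipschitz function on a compact, possibly empty, subset of $I$. Extend $g$ to a Lipschitz function on $\mathbb{R}$. The points where $g'$ does not exist or vanishes have an image under $g$ of measure zero. Choose $a\in(-\delta,\delta)$ outside this image and outside $g(\partial I)$.

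Let $E_1\in I$ be a zero of $\lambda_{P+aV}$. Then $E_1$ is interior to $I$ and $g'(E_1)\neq 0$. By the intermediate value theorem, $\lambda_{P+g(E)V}(E)=0$ for all $E$ near $E_1$. If $Q_{P+aV}(E_1,\nu)=0$, the function $E\mapsto Q_{P+g(E)V}(E,\nu)$ has a local minimum at $E_1$. Therefore
$$
\partial_EQ=-g'(E_1)\,\partial_aQ
$$
for all such $\nu$, and the zero is simple. Thus (1) is dense.

Suppose that (2) fails for $P$, at the energy $E_1$. For small $a$, the increasing function $f_{P+aV}$ has a unique zero $E(a)$. It satisfies $E(0)=E_1$ and $E'(a)=-\partial_af/\partial_Ef$. The second inequality in (\ref{push}) gives $\lambda_{P+aV}(E(a))\ge\kappa a>0$ for small $a>0$. Thus (2) holds for $P+aV$.
\end{proof}

\section{Hyperbolicity}

Fixed points are treated by raising the potential around them, as in \cite{CI}.

\begin{lem}\label{fixed}
The set $\mathfrak{O}_*\cap C^k(M)$ is dense in $C^k(M)$.
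\end{lem}

\begin{proof}
If $L+P$ has no minimal fixed point, then $P\in\mathfrak{O}_*$. Otherwise let $q$ be one. Choose a smooth $V\ge0$ that vanishes only at $q$ and has positive definite Hessian there, and let $\varepsilon>0$. By (\ref{min}), the point $q$ is still minimal for $L+P+\varepsilon V$. Applied to constant curves, (\ref{min}) also shows that a minimal fixed point minimizes the Lagrangian on the zero section. So $q$ is the only minimal fixed point of $L+P+\varepsilon V$.

If $q$ were not hyperbolic, the linearized Euler--Lagrange equation would have a non-zero periodic solution $\xi$, possibly constant. The second variation of the action of $L+P+\varepsilon V$ over one period would vanish on $\xi$. But this second variation is the sum of two terms. The first is the second variation for $L+P$, which is non-negative by (\ref{min}). The second is $\varepsilon\int d^2V(\xi,\xi)\,dt>0$. This is a contradiction.
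\end{proof}

The next lemma is the step that is special to the $C^3$-topology. It leaves a non-hyperbolic orbit and its multipliers unchanged, and destroys its minimality.

\begin{lem}\label{destroy}
Let $P\in C^3(M)$, and let $\gamma$ be a non-stationary minimal periodic orbit of $L+P$ that is not hyperbolic. There are potentials $V$, arbitrarily small in $C^3$ and each vanishing near $\gamma$, such that $\gamma$ is not minimal for $L+P+V$.
\end{lem}

\begin{proof}
Use a chart centered at $(P,\gamma)$. Let $E$ be the energy of $\gamma$ and $\sigma$ its graph. Put $x^*=\sigma(0)$ and $S=S_P(\cdot,\cdot,E)$.

Since there is a multiplier of modulus one, the linearized return map has a real orbit that is bounded and bounded away from zero. Hence (\ref{jacobi}) has a bounded real solution with
$$
\max\{|\xi_i|,|\xi_{i+1}|\}\ge1\qquad\text{for all }i.
$$
For $l\ge4$, repeat $\xi_0,\dots,\xi_{l-1}$ periodically, and put
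$$
\Sigma(\rho)=\sum_{i\in\mathbb{Z}/l}\big[S(x^*+\rho\xi_i,x^*+\rho\xi_{i+1})-S(x^*,x^*)\big].
$$
Let $\zeta_\rho$ be the corresponding closed broken extremal, parametrized as in (\ref{red}). The terms of order one and three cancel in the Taylor expansion of $\Sigma(\rho)+\Sigma(-\rho)$. The coefficient of $\rho^2$ is
$$
\sum_{i\in\mathbb{Z}/l}\big\langle\xi_i,\ S_{10}\xi_{i-1}+(S_{00}+S_{11})\xi_i+S_{01}\xi_{i+1}\big\rangle.
$$
By (\ref{jacobi}), only the terms $i=0$ and $i=l-1$ can be non-zero. As $S$ is $C^3$, we obtain for $\rho>0$
\begin{equation}\label{taylor}
\Sigma(\rho)+\Sigma(-\rho)\le C_1\rho^2+l\rho^3\,r(\rho),
\end{equation}
where $C_1$ and $r$ are independent of $l$, and $r(\rho)\to0$ as $\rho\to0$.

Choose a smooth $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. Given $\varepsilon>0$, set
$$
V=-\varepsilon\rho^3\,\chi\big(|x-\sigma(\tau)|/\rho\big)
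$$
in the tube, and $V=-\varepsilon\rho^3$ outside it. For small $\rho$, this function vanishes near $\gamma$ and satisfies $\|V\|_{C^3}\le C_2\varepsilon$, with $C_2$ independent of $\rho$.

The $i$-th piece $X$ of $\zeta_{\pm\rho}$ is $O(\rho)$-close to $\sigma$ in $C^1$, uniformly in $i$ and $l$. If $|\xi_i|\ge1$, then $|X-\sigma|\ge\rho/2$ on an interval $[0,\tau_1]$, where $\tau_1>0$ is independent of $i$, $l$ and $\rho$. At least $l/3$ indices have this property. Since $V\le0$ and $s$ is bounded below, we get
$$
\int_{\zeta_{\pm\rho}}V\,dt\le-\kappa\varepsilon\rho^3l,
$$
with $\kappa>0$ independent of $\varepsilon$, $\rho$ and $l$.

The curve $\gamma$ is still an orbit of energy $E$ for $L+P+V$, and its action is unchanged. Suppose that it is minimal. Apply (\ref{min}) to $\zeta_\rho$ and $\zeta_{-\rho}$, which are homologous to $l\gamma$, and add the two inequalities. By (\ref{taylor}),
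$$
0\le C_1\rho^2+l\rho^3\big(r(\rho)-2\kappa\varepsilon\big).
$$
This is false if we first fix $\rho$ so small that $r(\rho)<\kappa\varepsilon$, and then let $l\to\infty$.
\end{proof}

\begin{theo}\label{C3}
Let $k=3$. In a chart given by Theorem \ref{simple}, let $\mathfrak{B}$ be the set of $P\in\mathfrak{U}$ having a non-hyperbolic minimal orbit in the chart. Then $\mathfrak{B}$ is nowhere dense.
\end{theo}

\begin{proof}
By Lemma \ref{compact}, the set $\mathfrak{B}$ is closed in $\mathfrak{U}$. Suppose that it has interior points, and choose one of them, $P_1$, in $\mathfrak{U}'$. By (\ref{mono}), there are finitely many compact intervals $I_1,\dots,I_p\subset I$ and an open neighborhood $\mathfrak{V}\subset\mathfrak{B}$ of $P_1$ with the following property. For every $P\in\mathfrak{V}$, the function $\lambda_P$ is strictly monotone on each $I_i$ and has no zero in $I\setminus\bigcup I_i$.

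Let $\mathfrak{B}_i$ be the set of $P\in\mathfrak{V}$ for which $\lambda_P$ has a zero in $I_i$ whose orbit is minimal. These sets are closed in $\mathfrak{V}$ and cover it.

Take $P\in\mathfrak{B}_i$, with zero $E\in I_i$ and orbit $\gamma$. Let $V$ be given by Lemma \ref{destroy}, small enough that $P+V\in\mathfrak{V}$. Since $V$ vanishes near $\gamma$, the orbit of the chart for $(P+V,E)$ is again $\gamma$, and $\lambda_{P+V}(E)=0$. By strict monotonicity, $E$ is the only zero of $\lambda_{P+V}$ in $I_i$. Its orbit is not minimal, so $P+V\notin\mathfrak{B}_i$.

Thus every $\mathfrak{B}_i$ is nowhere dense. Finitely many such sets cannot cover $\mathfrak{V}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{cover}, countably many charts given by Theorem \ref{simple} contain all non-degenerate minimal periodic orbits of all potentials. Remove from $C^k(M)$ the complement of $\mathfrak{O}_*$, the meager set excluded in Theorem \ref{nondeg}, and the set $\mathfrak{U}\setminus\mathfrak{U}'$ for each of these charts. The remaining set is residual.

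Let $P$ belong to it, and let $\gamma$ be a non-hyperbolic minimal periodic orbit of $L+P$. Then $\gamma$ is non-stationary and non-degenerate, so it corresponds to a zero of $\lambda_P$ in one of the charts. Each chart has finitely many zeros, so there are at most countably many such orbits. By (\ref{mono}), $\lambda_P$ changes sign at the zero, which proves the assertion about the continuation.

If $[\gamma]=0$ in $H_1(M,\mathbb{R})$, the equality in (\ref{min}) gives $F_P(x_P(E),E)=0$. This is excluded by Theorem \ref{simple}(2). If $n=2$, then $\gamma$ is one-sided by Lemma \ref{criterion}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\ge3$. In case (ii) there are no one-sided curves, and in case (iii) there are no non-zero real homology classes. In these cases the residual set of Theorem \ref{general} has the required property. If $k=3$ and $M$ is arbitrary, we remove in addition the set $\mathfrak{B}$ of Theorem \ref{C3} for each of the countably many charts. The remaining set is residual, and its elements have no non-hyperbolic minimal periodic orbit.

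In each of these cases, the open set $\mathfrak{O}_N\cap C^k(M)$ contains a residual set and is therefore dense. Finally, $C^3(M)$ is dense in $C^2(M)$, so $\mathfrak{O}_N$ is open and dense in $C^2(M)$ for every $M$. For $k=2$ we take $\mathfrak{P}=\bigcap_{N\in\mathbb N}\mathfrak{O}_N$.
\end{proof}

\section{Persistence of non-hyperbolicity}

Assume that $M$ satisfies neither (ii) nor (iii). We construct a family of orbits that undergoes period doubling. We then show, by means of a subsolution of the Hamilton--Jacobi equation, that the bifurcating orbit is minimal for every $C^4$-small perturbation.

Choose a smooth embedded closed curve $\Gamma$ with $[\Gamma]\ne0$ in $H_1(M,\mathbb{R})$. If $n\ge3$, such a curve exists by general position. If $n=2$, then $M$ is a connected sum of at least two projective planes, and we take the core of a cross-cap, which is one-sided.

Vector bundles over a circle are classified by rank and orientability. So in both cases $\Gamma=\{x=0\}$ has a tubular neighborhood
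$$
\{(\tau,x):|x|<2\}\big/\ (\tau,x)\sim(\tau+1,Ox),
$$
where $O$ is diagonal with entries $\pm1$ and {\it its first entry is $-1$}. In this section we write $x=(x^1,z)\in\mathbb{R}\times\mathbb{R}^{n-2}$. The variable $z$ is absent if $n=2$. Put
$$
u=\tau-\tfrac12|z|^2,\qquad b=e^{-(x^1)^2}.
$$
Choose on $M$ a smooth closed 1-form $\eta$, a Riemannian metric $g$, and a smooth function $W\ge0$ vanishing only on $\Gamma$, such that on $\{|x|\le1\}$
$$
\eta=du,\qquad g=b\,(d\tau^2+|dx|^2),\qquad W=|x|^4/b.
$$
The form $\eta$ exists because some class in $H^1(M,\mathbb{R})$ takes the value $1$ on $\Gamma$, and a representative of this class differs from $du$ by an exact form on the tube. Define
$$
L_0=\tfrac12|\dot q|_g^2+\tfrac12\big(|\eta|_g^2+W\big),\qquad H_0=\tfrac12\big(|p|_g^2-|\eta|_g^2-W\big).
$$
Then
\begin{equation}\label{strict}
H_0(q,\eta(q))=-\tfrac12W(q)<0\qquad\text{for }q\notin\Gamma.
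\end{equation}

Write $p=(p_\tau,y)$ on $\{|x|\le1\}$. The part of the level $\{H_0-P=E\}$ where $p_\tau>0$ is given by $p_\tau=-\bar H$, with
$$
\bar H(\tau,x,y)=-\sqrt{1+|z|^2+|x|^4+2b(E+P)-|y|^2}.
$$
The orbits on it, parametrized by $\tau$, are those of the Hamiltonian $\bar H$. The return map is the time-one map followed by $(x,y)\mapsto(Ox,Oy)$. Let $\bar H_0$ denote the function $\bar H$ for $E=0$ and $P=0$, and put $B=\operatorname{diag}(0,-1,\dots,-1)$.

Let $P_j$ be any sequence tending to $0$ in $C^4$. To prove Theorem \ref{counter}, it suffices to find a minimal periodic orbit of $L_0+P_j$ with multiplier $-1$ for all large $j$.

\begin{lem}\label{orbit}
For large $j$ there are energies $E_j\to0$ with the following properties, where $\bar H_j$ is the function $\bar H$ for $(E_j,P_j)$.
\begin{enumerate}
\item The Hamiltonian $\bar H_j$ has a solution $(x_j,y_j)(\tau)$, tending to $0$ in $C^1$, that defines a fixed point of the return map with multiplier $-1$.
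\item There are symmetric matrices $B_j(\tau)$, tending to $B$ in $C^1$, with $B_j(\tau+1)=OB_j(\tau)O$, that solve along this solution the Riccati equation
$$
B_j'+\partial_{xx}\bar H_j+\partial_{xy}\bar H_j\,B_j+B_j\,\partial_{yx}\bar H_j+B_j\,\partial_{yy}\bar H_j\,B_j=0.
$$
\end{enumerate}
\end{lem}

\begin{proof}
For $P=0$ and small $E$, the origin is a solution. The linearized equations are
$$
(x^1)''=-\frac{2E}{1+2E}\,x^1,\qquad z''=\frac{1}{1+2E}\,z.
$$
At $E=0$, the linearized return map $\Pi_0$ consists of the block $-\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and of hyperbolic blocks whose eigenvalues have moduli $e$ and $e^{-1}$. As $1$ is not an eigenvalue, the fixed point persists for small $(E,P)$. Its linearization $\Pi(E,P)$ is continuous in $(E,P)$.

For $P=0$, the first block contributes the factor $2-2\cos\sqrt{2E/(1+2E)}$ to $\det(\Pi+\mathrm{Id})$. For small $E\ne0$ this factor has the sign of $E$, while the other factors do not vanish. So for each small $\delta>0$ and all large $j$, the function $\det(\Pi(\cdot,P_j)+\mathrm{Id})$ changes sign on $[-\delta,\delta]$. This gives energies $E_j\to0$ satisfying (1).

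Let $\Pi_j=\Pi(E_j,P_j)$. Let $\Lambda_j$ be spanned by an eigenvector of $\Pi_j$ for $-1$ and by the spectral subspace of the eigenvalues of modulus less than $\frac12$. This space is invariant and has dimension $n-1$. It is Lagrangian, because generalized eigenspaces are symplectically orthogonal unless the product of their eigenvalues is $1$.

The kernel of $\Pi_0+\mathrm{Id}$ is the $x^1$-axis, so the line of the eigenvector tends to this axis. The spectral subspace tends to the stable subspace of $\Pi_0$. Hence $\Lambda_j$ tends to $\{y=Bx\}$, which is invariant under the linearized flow of $\bar H_0$.

For large $j$, the images of $\Lambda_j$ under the linearized flow of $\bar H_j$, for $\tau\in[0,1]$, are therefore graphs of symmetric matrices $B_j(\tau)$ converging uniformly to $B$. Such matrices solve the Riccati equation, which gives convergence in $C^1$. The invariance of $\Lambda_j$ under $\Pi_j$ gives $B_j(1)=OB_j(0)O$, and we extend $B_j$ to all $\tau$ accordingly.
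\end{proof}

Let $\gamma_j$ be the periodic orbit of $L_0+P_j$ defined by $(x_j,y_j)$.

\begin{lem}\label{sub}
For large $j$ there are $C^1$ functions $u_j(\tau,x)$ and numbers $\kappa_j\to1$ such that
\begin{enumerate}
\item $u_j(\tau+1,Ox)=u_j(\tau,x)+\kappa_j$, and $u_j\to u$ in $C^1$ on compact sets;
\item $H_0(q,du_j)-P_j\le E_j$ on $\{|x|\le\frac14\}$;
\item $du_j$ coincides along $\gamma_j$ with the momentum of $\gamma_j$.
\end{enumerate}
\end{lem}

\begin{proof}
With $\xi=x-x_j(\tau)$, put
$$
u_j=\varphi_j(\tau)+\langle y_j(\tau),\xi\rangle+\tfrac12\langle B_j(\tau)\xi,\xi\rangle+C_j(\tau,\xi).
$$
Here $\varphi_j(0)=0$ and $\varphi_j'=\langle y_j,x_j'\rangle-\bar H_j(\tau,x_j,y_j)$, and $C_j(\tau,\cdot)$ is a cubic form to be chosen. Let $\kappa_j=\varphi_j(1)$. Since $\varphi_j'\to1$ uniformly, $\kappa_j\to1$.

Consider
$$
R_j(\tau,\xi)=\big[\partial_\tau u_j+\bar H_j(\tau,x,\partial_xu_j)\big]_{x=x_j(\tau)+\xi}.
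$$
In its Taylor expansion in $\xi$, the terms of order $0$, $1$ and $2$ vanish. This follows respectively from the choice of $\varphi_j$, from Hamilton's equations and from the Riccati equation. The contribution of $C_j$ to order $2$ is $\langle\partial_\xi C_j,\partial_y\bar H_j-x_j'\rangle=0$. The term of order $3$ vanishes if
\begin{equation}\label{homological}
\partial_\tau C_j+\langle\partial_\xi C_j,A_j(\tau)\xi\rangle=-K_j(\tau,\xi).
\end{equation}
Here $A_j=\partial_{yx}\bar H_j+\partial_{yy}\bar H_j\,B_j$, and $K_j$ is the cubic Taylor term of $\xi\mapsto\bar H_j(\tau,x_j+\xi,y_j+B_j\xi)$. We have $A_j\to B$ uniformly. We also have $K_j\to0$ uniformly, because $\bar H_0$ is even in $(x,y)$.

Equation (\ref{homological}) is a linear ordinary differential equation in the space of cubic forms. We impose the boundary condition $C_j(1,O\xi)=C_j(0,\xi)$. A solution $C$ of the limiting homogeneous problem satisfies
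$$
C(0,Oe^B\xi)=C(0,\xi).
$$
The substitution $Oe^B$ multiplies the monomial $(\xi^1)^3$ by $-1$, and every other cubic monomial by a number of modulus less than one. Hence $C=0$. For large $j$ the boundary value problem thus has a unique solution, and this solution tends to $0$ in $C^1$. We extend it by $C_j(\tau+1,O\xi)=C_j(\tau,\xi)$, which preserves the equation. This proves (1). Assertion (3) follows from $R_j(\tau,0)=0$ and $\partial_xu_j(\tau,x_j)=y_j$.

The function $u_j$ is a polynomial in $\xi$ whose coefficients converge in $C^1$ on $[0,1]$. Moreover $\bar H_j\to\bar H_0$ in $C^4$ near the graph of $\partial_xu$. Therefore $R_j$ and its $\xi$-derivatives up to order four converge, uniformly for $|\xi|\le\frac12$, to those of
$$
R(\xi)=\big[\partial_\tau u+\bar H_0(x,\partial_xu)\big]_{x=\xi}=1-\sqrt{1+|\xi|^4}\le-\tfrac13|\xi|^4.
$$
Both $R_j$ and $R$ have zero 3-jet at $\xi=0$. By Taylor's formula, $|R_j-R|\le\varepsilon_j|\xi|^4$ with $\varepsilon_j\to0$. So for large $j$ we have $R_j\le0$ on $\{|\xi|\le\frac12\}$, and this set contains $\{|x|\le\frac14\}$. There
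$$
0<\partial_\tau u_j\le-\bar H_j(\tau,x,\partial_xu_j),
$$
and squaring gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
By Lemma \ref{sub}(1), the difference $u_j-\kappa_ju$ is a single-valued function on the tube, and it tends to $0$ in $C^1$. Let $\chi$ be a smooth function supported in $\{|x|<1\}$ and equal to $1$ near $\{|x|\le\frac14\}$. Put
$$
\eta_j=\kappa_j\eta+d\big(\chi\,(u_j-\kappa_ju)\big).
$$
Then $\eta_j=du_j$ on $\{|x|\le\frac14\}$, and $\eta_j\to\eta$ uniformly on $M$. For large $j$ we have
$$
H_0(q,\eta_j(q))-P_j(q)\le E_j\qquad\text{for all }q\in M.
$$
This follows from Lemma \ref{sub}(2) on $\{|x|\le\frac14\}$. Elsewhere it follows from (\ref{strict}), since $W$ is bounded away from zero there.

By the Fenchel inequality, every closed curve $\zeta$ satisfies
$$
\int_\zeta(L_0+P_j+E_j)\,dt\ge\int_\zeta\eta_j=\langle\kappa_j[\eta],[\zeta]\rangle.
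$$
By Lemma \ref{sub}(3), equality holds for $\zeta=\gamma_j$. This is (\ref{min}), so $\gamma_j$ is minimal. By Lemma \ref{orbit} it has the multiplier $-1$. Since the sequence $P_j\to0$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
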